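\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\Comp}{\mathbb{C}}
\newcommand{\n}{\mathbb{N}}
\newcommand{\re}{\mathbb{R}}
\newcommand{\z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}

\begin{document}

\title{A $\Lambda(1)$-set of integers which is not a $\Lambda(2)$-set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Rudin's $\Lambda(p)$-set problem asks whether the class of $\Lambda(p)$-sets depends on $p$. Bourgain solved it for $p>2$, but no two classes with $p\leq 2$ were known to differ. We construct a set of integers which is $\Lambda(1)$ but not $\Lambda(2)$. More generally, for every $0<q\leq 2$ we construct a $\Lambda(0.52\,q)$-set which is not $\Lambda(q)$, and its moment inequality holds with coefficients in any complex Banach space. As applications, $L^1(\T)$ has a reflexive translation invariant subspace which is not isomorphic to a Hilbert space, and $SU(2)$ and the free orthogonal quantum groups $O_N^+$ have central $\Lambda(1)$-sets which are not central $\Lambda(2)$-sets.
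\end{abstract}

\maketitle

\section{Introduction}

The Khintchine inequality says two things about Rademacher series: their $L^p$-norms are equivalent to each other, and they are equivalent to the $\ell^2$-norm of the coefficients. Rudin \cite{Ru60} introduced $\Lambda(p)$-sets to study these phenomena for Fourier series. For $0<p<\infty$, a set $E\subseteq \z$ is a {\it $\Lambda(p)$-set} if
\begin{equation}\label{eq-lambda}
\Big\Vert\sum_{k\in E}a_kz^k\Big\Vert_{L^p(\T)}\lesssim \Big\Vert\sum_{k\in E}a_kz^k\Big\Vert_{L^r(\T)}
\end{equation}
for some, equivalently all, $0<r<p$. Here the sums are finite, $\lesssim$ denotes an inequality up to a constant independent of the coefficients, and $\approx$ will denote such inequalities in both directions. The condition becomes stronger as $p$ increases, and $\Lambda(2)$ is exactly the Khintchine inequality
\begin{equation}\label{eq-khintchine}
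\Big\Vert\sum_{k\in E}a_kz^k\Big\Vert_{L^1(\T)}\approx \Big(\sum_{k\in E}|a_k|^2\Big)^{\frac12}.
\end{equation}
The {\it $\Lambda(p)$-set problem} of \cite{Ru60} asks whether these classes are distinct. Its history divides at the exponent $2$.

(1) For $p>2$ there is a $\Lambda(p)$-set which is not $\Lambda(q)$ for any $q>p$. Rudin proved this for even integers and Bourgain \cite{Bo89} for all $p>2$. Talagrand \cite{Ta95} gave another proof.

(2) For $p<2$ the same statement is false. Using a theorem of Rosenthal \cite{Ro73}, Bachelis and Ebenstein \cite{BaEb74} showed for $1\leq p<2$ that every $\Lambda(p)$-set is $\Lambda(p+\varepsilon)$ for some $\varepsilon>0$. Hare \cite{Ha88} extended this to $0<p<2$. These results leave open whether the improvement always continues up to $2$, that is, whether \eqref{eq-lambda} always implies \eqref{eq-khintchine}. To the best of our knowledge, no two of the classes with $0<p\leq 2$ have been separated before. We refer to \cite{Bo01} for a survey.

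The usual way to prove \eqref{eq-lambda} is to bound a moment of order greater than $2$ and then to interpolate. The same method is used in noncommutative harmonic analysis \cite{Har99,Wa17}. For instance, Youn \cite{Yo24} bounds the moments of order $2^k$ of central Fourier series on a large class of non-Kac compact quantum groups, with operator coefficients, and deduces that all $L^p$-norms, $1\leq p<\infty$, of scalar central series are equivalent. Such an argument always yields \eqref{eq-khintchine} as well, so it cannot distinguish exponents below $2$.

The purpose of this paper is to show that \eqref{eq-lambda} does not imply \eqref{eq-khintchine}. Let $0<q\leq 2$ and $p=0.52\,q$. We construct a set $E$ of positive integers which is {\it not a $\Lambda(q)$-set}, although
\begin{equation}\label{eq-main}
\Big\Vert\sum_{k\in E}x_kz^k\Big\Vert_{L^p(\T;X)}\lesssim \Big\Vert\sum_{k\in E}x_kz^k\Big\Vert_{L^r(\T;X)}
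\end{equation}
for all $0<r<p$ and all complex Banach spaces $X$ (Theorem \ref{thm-main}). In particular, there is a $\Lambda(1)$-set which is not a $\Lambda(2)$-set, and there are infinitely many distinct classes below $2$. We do not separate $\Lambda(p)$ from $\Lambda(q)$ when $0.52\,q<p<q\leq 2$, and we do not decide whether every $\Lambda(2)$-set is $\Lambda(2+\varepsilon)$ for some $\varepsilon>0$.

In Section 3 we prove a moment inequality which makes no use of the $L^2$-norm (Theorem \ref{thm-criterion}). Its simplest form is as follows. Let $f$ be an analytic polynomial of total degree at most $d$ on $\T^n$. Suppose that its spectrum lies in one coset of a lattice whose non-zero vectors have $\ell^1$-norm at least $\ell$. Then
\begin{equation}\label{eq-simple}
\Big(1-\frac{pd}{4\ell}\Big)\norm{f}_{L^p(\T^n;X)}^p\leq \norm{f}_{L^{p/2}(\T^n;X)}^p .
\end{equation}
The reason is that analyticity bounds the mean frequency of the function $\norm{f(z)}_X^{p/2}$ by $pd/4$, while the lattice gives this function a spectral gap.

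In Section 4 we apply the inequality to random lattices of exponentially large index in $\z^n$. The index can be chosen large enough to give the spectral gap at the exponent $p$, and small enough that a polynomial concentrated in $L^q$ stays concentrated after periodization. We then combine these finite examples into one set of integers and give the two applications.

Two ingredients have well-known predecessors. The frequency bound is a weighted form of the Hardy--Stein identity \cite{St33}; see \cite{Ca91} for related identities in many variables. The comparison of a spectral gap with the periodization of a concentrated function comes from the Fourier-analytic proofs of the linear programming bound for codes \cite{FrTi05,NaSa09}.

\section{Preliminaries}

\subsection{Vector-valued Fourier series}

We regard $\T$ as the unit circle and write $dz$ for the Haar probability measure on $\T^n$. Banach spaces are complex. For $E\subseteq\z^n$, an {\it $E$-polynomial} is a finite sum $f(z)=\sum_{\gamma\in E}x_\gamma z^\gamma$ with coefficients in a Banach space $X$. We write
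\begin{equation}
\norm{f}_p=\Big(\int_{\T^n}\norm{f(z)}_X^p\,dz\Big)^{\frac1p},\qquad 0<p<\infty .
\end{equation}
By H\"older's inequality, if $\norm{f}_p\lesssim\norm{f}_r$ holds on a class of functions for one $r<p$, then all $\norm{\cdot}_r$ with $0<r\leq p$ are equivalent on that class. We say that $E$ has {\it property $(p,K)$} if
\begin{equation}\label{eq-pK}
\norm{f}_p^p\leq K\norm{f}_{p/2}^p
\end{equation}
for all Banach spaces $X$ and all $X$-valued $E$-polynomials $f$. Finally, we put
\begin{equation}
\Sigma_{n,d}=\left\{\gamma\in\n_0^n:\gamma_1+\cdots+\gamma_n\leq d\right\}.
\end{equation}

\subsection{Logarithmically plurisubharmonic functions}

If $V$ is a smooth positive function on a planar domain and $\log V$ is subharmonic, then
\begin{equation}\label{eq-subharmonic}
\Delta V\geq \frac{|\nabla V|^2}{V}=4\,|\nabla V^{\frac12}|^2 .
\end{equation}
Let $\mathcal{U}_n(m)$ be the set of smooth functions $U:\Comp^n\rightarrow(0,\infty)$ such that $\log U$ is plurisubharmonic and $U(z)=O(|z|^m)$ at infinity. For such a function,
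\begin{equation}\label{eq-degree}
\frac{d}{dr}\Big|_{r=1}\int_{\T^n}U(rz)\,dz\leq m\int_{\T^n}U(z)\,dz .
\end{equation}
Indeed, let $N(y)=\int_{\T^n}U(e^yz)\,dz$. Apply \eqref{eq-subharmonic} to $V(y,\theta)=U(e^{y+i\theta}z)$ and integrate in $\theta$ and $z$. The Cauchy--Schwarz inequality gives $N''\geq (N')^2/N$, so $\log N$ is convex. Since $\log N(y)\leq my+O(1)$ as $y\rightarrow\infty$, its derivative is at most $m$.

Let $f$ be an $X$-valued $\Sigma_{n,d}$-polynomial. Choose a sequence $(x_j^*)$ in the unit ball of $X^*$ which norms the span of the coefficients of $f$, and set
\begin{equation}\label{eq-approx}
U_k(z)=\Big(k^{-2k}+\sum_{j=1}^k|x_j^*(f(z))|^{2k}\Big)^{\frac{p}{2k}} .
\end{equation}
The logarithm of a sum of squared moduli of holomorphic functions is plurisubharmonic, so $U_k\in\mathcal{U}_n(pd)$. Moreover, $U_k(z)\rightarrow\norm{f(z)}_X^p$ pointwise and boundedly on $\T^n$.

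\subsection{Sums of independent random vectors}

We use three standard inequalities from \cite[Lemma 2.6, Propositions 2.3 and 6.8]{LeTa91}. If $Y_1,\dots,Y_N$ are independent non-negative random variables, then
\begin{equation}\label{eq-max}
\Prob\big(\max_jY_j>u\big)\geq\frac{\sum_j\Prob(Y_j>u)}{1+\sum_j\Prob(Y_j>u)} .
\end{equation}
Let $S$ be the sum of bounded, independent and symmetric random vectors $\eta_1,\dots,\eta_N$, and let $0<p<\infty$. L\'evy's inequality gives
\begin{equation}\label{eq-levy}
\Ex\max_j\norm{\eta_j}^{\frac p2}\leq 2\,\Ex\norm{S}^{\frac p2}.
\end{equation}
The Hoffmann-J{\o}rgensen inequality, combined with Markov's inequality, gives
\begin{equation}\label{eq-HJ}
\Ex\norm{S}^p\leq C_p\Big(\Ex\max_j\norm{\eta_j}^p+\big(\Ex\norm{S}^{\frac p2}\big)^2\Big),
\end{equation}
where $C_p$ depends only on $p$.

\section{A moment inequality for lattice points in a simplex}

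We will measure frequencies with the weight
\begin{equation}
W(x)=|x|+\frac12-\frac23e^{-|x|},\qquad x\in\re .
\end{equation}
It is even, it is increasing on $[0,\infty)$, and it satisfies $W(0)=-\frac16$ and $W(x)\geq|x|-\frac16$. The following estimate in one variable is the main analytic step.

\begin{lemma}\label{lem-main}
Let $U:\Comp\rightarrow(0,\infty)$ be smooth with $\log U$ subharmonic, and let $g$ be the restriction of $U^{\frac12}$ to $\T$. Then, for every $s>0$,
\begin{equation}
\sum_{k\in\z}W(sk)\,|\widehat g(k)|^2\leq\frac s4\cdot\frac{d}{dr}\Big|_{r=1}\int_\T U(rz)\,dz .
\end{equation}
\end{lemma}

\begin{proof}
Put $G(y,\theta)=U(e^{-y+i\theta})^{\frac12}$ for $y\geq0$. This function is bounded, and its first and second derivatives are $O(e^{-y})$. In this proof, $\norm{\cdot}$ is the $L^2(\T)$-norm in the variable $\theta$. Let $M(y)=\norm{G(y,\cdot)}^2$, so that the derivative in the statement equals $-M'(0)$. Integrating \eqref{eq-subharmonic} in $\theta$ gives
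\begin{equation}\label{eq30}
\tfrac14M''(y)\geq\norm{\nabla G(y,\cdot)}^2 .
\end{equation}

Set $Y=\frac s2$ and $b=\frac1{2s}$, and define
\begin{equation}
\omega(y)=e^{4b\min(y,Y)},\qquad \Psi=\omega^{\frac12}G .
\end{equation}
Let $I=\int_0^Y\norm{\Psi}^2dy$ and $J=\norm{\Psi(Y,\cdot)}^2-\norm{\Psi(0,\cdot)}^2$. Integrating by parts twice, we get
\begin{equation}\label{eq31}
\frac14\int_0^\infty\omega M''\,dy=-\frac14M'(0)-bJ+4b^2I .
\end{equation}
We have $\omega^{\frac12}\partial_yG=\partial_y\Psi-2b\Psi$ for $y<Y$, and $\omega^{\frac12}\partial_yG=\partial_y\Psi$ for $y>Y$. Hence
\begin{equation}\label{eq32}
\int_0^\infty\omega\norm{\nabla G}^2dy=\int_0^\infty\norm{\nabla\Psi}^2dy-2bJ+4b^2I .
\end{equation}
Let $\psi_k(y)$ be the $k$-th Fourier coefficient of $\Psi(y,\cdot)$. Combining \eqref{eq30}, \eqref{eq31} and \eqref{eq32} with Parseval's identity, we obtain
\begin{equation}\label{eq33}
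-\frac14M'(0)\geq\int_0^\infty\norm{\nabla\Psi}^2dy-bJ=\sum_{k\in\z}\mathcal{E}_k,
\end{equation}
where
\begin{equation}
\mathcal{E}_k=\int_0^\infty\big(|\psi_k'|^2+k^2|\psi_k|^2\big)dy+b|\psi_k(0)|^2-b|\psi_k(Y)|^2 .
\end{equation}

Fix $k$, and write $\psi_k(y)=ce^{-|k|y}+\chi(y)$ with $c=\widehat g(k)$. Then $\chi$ is bounded and $\chi(0)=0$. The cross term in the integral above equals
\begin{equation}
-2|k|\,\mathrm{Re}\Big(\overline c\int_0^\infty\big(e^{-|k|y}\chi(y)\big)'dy\Big)=0 .
\end{equation}
Since $\int_0^Y|\chi'|^2dy\geq|\chi(Y)|^2/Y=4b|\chi(Y)|^2$, it follows that
\begin{equation}
\int_0^\infty\big(|\psi_k'|^2+k^2|\psi_k|^2\big)dy\geq|k||c|^2+4b|\chi(Y)|^2 .
\end{equation}
On the other hand, $|\psi_k(Y)|^2\leq\frac43e^{-s|k|}|c|^2+4|\chi(Y)|^2$. Therefore
\begin{equation}
\mathcal{E}_k\geq\Big(|k|+b-\frac{4b}3e^{-s|k|}\Big)|c|^2=\frac1sW(sk)\,|\widehat g(k)|^2,
\end{equation}
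and the lemma follows from \eqref{eq33}.
\end{proof}

Applying the lemma in each variable gives a sufficient condition for property $(p,K)$.

\begin{theorem}\label{thm-criterion}
Let $\Gamma$ be a subgroup of $\z^n$, and let $s,\sigma>0$ satisfy
\begin{equation}\label{eq-gap}
\sum_{i=1}^nW(st_i)\geq\sigma\qquad\text{for all }t\in\Gamma\setminus\{0\}.
\end{equation}
Suppose that $E\subseteq\Sigma_{n,d}$ is contained in one coset of $\Gamma$. If $p>0$ and $spd<4\sigma$, then $E$ has property $(p,K)$ with
\begin{equation}
K=\frac{\sigma+n/6}{\sigma-spd/4}.
\end{equation}
\end{theorem}

\begin{proof}
Let $f$ be an $X$-valued $E$-polynomial, let $U=U_k$ be given by \eqref{eq-approx}, and let $g$ be the restriction of $U^{\frac12}$ to $\T^n$. Translation by an element of the annihilator $\Gamma^\perp\subseteq\T^n$ multiplies $f$ by a scalar of modulus one. Thus $g$ is invariant under $\Gamma^\perp$, and $\widehat g$ is supported in $\Gamma$.

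Apply Lemma \ref{lem-main} in the variable $z_i$, with the other variables fixed on $\T$, and integrate over those variables. Summing over $i$ and using \eqref{eq-degree}, we get
\begin{equation}
\sum_{t\in\Gamma}\Big(\sum_{i=1}^nW(st_i)\Big)|\widehat g(t)|^2\leq\frac s4\cdot\frac{d}{dr}\Big|_{r=1}\int_{\T^n}U(rz)\,dz\leq\frac{spd}4\norm{g}_2^2 .
\end{equation}
By \eqref{eq-gap}, the left-hand side is at least
\begin{equation}
-\frac n6|\widehat g(0)|^2+\sigma\big(\norm{g}_2^2-|\widehat g(0)|^2\big).
\end{equation}
Hence $\norm{g}_2^2\leq K|\widehat g(0)|^2$, that is, $\int U_k\,dz\leq K\big(\int U_k^{1/2}dz\big)^2$. Letting $k\rightarrow\infty$ gives \eqref{eq-pK}.
\end{proof}

\begin{remark}
If the non-zero vectors of $\Gamma$ have $\ell^1$-norm at least $\ell$, we may take $\sigma=s\ell-\frac n6$ and let $s\rightarrow\infty$. This proves \eqref{eq-simple}. In the construction below, \eqref{eq-simple} alone would allow only the ratios $p/q<e/6=0.453\ldots$. The weight $W$ takes the ratio beyond $\frac12$, as is needed for the pair $\Lambda(1)$, $\Lambda(2)$.
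\end{remark}

\section{Main examples}

Throughout Subsections 4.1--4.3 we fix $0<q\leq2$ and $p=0.52\,q$. Our goal is the following theorem.

\begin{theorem}\label{thm-main}
There are a set $E$ of positive integers and a constant $K$ such that $E$ has property $(p,K)$ but is not a $\Lambda(q)$-set. In particular, $E$ satisfies \eqref{eq-main} and is a $\Lambda(r)$-set for every $0<r\leq p$.
\end{theorem}

The proof rests on the numerical inequality
\begin{equation}
0.52\cdot\frac34\big(e^{\frac76}-e^{\frac12}\big)=0.6093\ldots<0.6157\ldots=\frac{e^2}{12}.
\end{equation}
We use polynomials of degree about $Ln/q$ in $n$ variables, where $L$ is a large constant. In Subsection 4.1 we find such a polynomial whose $L^q$-mass is concentrated on a set of measure at most $(0.615L)^{-n}$. In Subsection 4.2 we show that a random lattice of index about $(0.612L)^n$ satisfies the hypothesis of Theorem \ref{thm-criterion} and preserves this concentration. In Subsection 4.3 we pass to the integers.

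\subsection{Concentrated analytic polynomials}

For $0<\rho<1$, put $\tau=\rho^2$ and
\begin{equation}
h(z)=\Big(\frac{(1-\tau)^3}{1+\tau}\Big)^{\frac12}\frac1{(1-\rho z)^2},\qquad m(R)=\int_\T|h(Rz)|^2dz .
\end{equation}
The expansion $(1-\rho z)^{-2}=\sum_{k\geq0}(k+1)\rho^kz^k$ gives, for $R<1/\rho$,
\begin{equation}
m(R)=\frac{(1-\tau)^3}{1+\tau}\cdot\frac{1+\tau R^2}{(1-\tau R^2)^3}.
\end{equation}
In particular,
\begin{equation}
m(1)=1,\qquad m'(1)=\frac{4\tau(2+\tau)}{1-\tau^2}.
\end{equation}
The same expansion gives $\int_\T|h|^2z^kdz=\rho^k\big(1+k\frac{1-\tau}{1+\tau}\big)$ for $k\geq0$. Since $\log|1-\rho z|^{-4}=4\,\mathrm{Re}\sum_{k\geq1}\rho^kz^k/k$, the entropy $H=\int_\T|h|^2\log|h|^2dz$ equals
\begin{align}
H&=\log\frac{(1-\tau)^3}{1+\tau}+4\sum_{k\geq1}\tau^k\Big(\frac1k+\frac{1-\tau}{1+\tau}\Big)\\
&=\frac{4\tau}{1+\tau}-\log(1-\tau^2).
\end{align}
As $\rho\rightarrow1$, we have $m'(1)\rightarrow\infty$ and $e^H/m'(1)\rightarrow e^2/12>0.615$. We can therefore fix $\rho$ and $L$ such that
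\begin{equation}\label{eq-L}
L\geq10^4,\qquad L>m'(1),\qquad e^H>0.615L .
\end{equation}

The function $h$ has no zeros in the disc $|z|<1/\rho$, so it has a holomorphic power $h^{2/q}$ there. Define
\begin{equation}
F_n(z)=\prod_{i=1}^nh(z_i)^{\frac2q},\qquad A_n=\left\{z\in\T^n:|F_n(z)|^q\geq(0.615L)^n\right\}.
\end{equation}
Then $\norm{F_n}_q=1$, and so $A_n$ has measure at most $(0.615L)^{-n}$. Let $d_n=\lfloor Ln/q\rfloor$, and let $P_n$ be the Taylor polynomial of $F_n$ of total degree $d_n$.

\begin{lemma}\label{lem-peak}
We have $\norm{F_n-F_n1_{A_n}}_q\rightarrow0$ and $\norm{F_n-P_n}_q\rightarrow0$ as $n\rightarrow\infty$.
\end{lemma}

\begin{proof}
With respect to the probability measure $|F_n|^qdz$, the function $\log|F_n|^q$ is a sum of $n$ independent, identically distributed bounded variables with mean $H$. The first assertion follows from \eqref{eq-L} and the law of large numbers.

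Since $m'(1)<L$, there is $R_2\in(1,1/\rho)$ with $m(R_2)<R_2^L$. Choose $R_1\in(1,R_2)$ with $m(R_2)<R_1^L$. For $z\in\T^n$, let $F_n^*(z)=\max_{|\zeta|=R_1}|F_n(\zeta z)|$. The Cauchy estimates for $\zeta\mapsto F_n(\zeta z)$ give
\begin{equation}
|F_n(z)-P_n(z)|\leq\frac{R_1^{-d_n}}{R_1-1}F_n^*(z).
\end{equation}
The subharmonicity of $\zeta\mapsto|F_n(\zeta z)|^q$ gives
\begin{equation}
F_n^*(z)^q\leq\frac{R_2+R_1}{R_2-R_1}\int_\T|F_n(R_2\zeta z)|^qd\zeta .
\end{equation}
Integrating in $z$, we obtain $\norm{F_n-P_n}_q^q=O\big(R_1^{-Ln}m(R_2)^n\big)$, which tends to $0$.
\end{proof}

\subsection{Random lattices}

We now construct the finite examples. The first step of the proof is the Gilbert--Varshamov counting argument for the weight $W$.

\begin{proposition}\label{prop-finite}
For all sufficiently large $n$, there are a set $E_n\subseteq\Sigma_{n,d_n}$ with property $(p,1200)$ and a scalar $E_n$-polynomial $f_n$, such that $\norm{f_n}_q\rightarrow1$ and $\norm{f_n}_{q/2}\rightarrow0$ as $n\rightarrow\infty$.
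\end{proposition}

\begin{proof}
Choose a prime $Q$ with $(0.612L)^n\leq Q\leq2(0.612L)^n$. Let $a$ be uniformly distributed on $(\z/Q\z)^n$, and put
\begin{equation}
\Gamma=\left\{t\in\z^n:a\cdot t\equiv0\bmod Q\right\},\qquad\xi=\big(e^{2\pi ia_1/Q},\dots,e^{2\pi ia_n/Q}\big).
\end{equation}

{\it Step 1: the spectral gap.} Let $s=(0.13L)^{-1}$ and $\sigma=1.001\,n$. Note that $spd_n/4\leq n$. The substitution $v=e^{-|x|}$ gives
\begin{equation}
\int_\re e^{-W(x)}dx=2e^{-\frac12}\int_0^1e^{\frac{2v}3}dv=3\big(e^{\frac16}-e^{-\frac12}\big)<1.725 .
\end{equation}
As $W$ is even and increasing on $[0,\infty)$, we get
\begin{equation}
\sum_{k\in\z}e^{-W(sk)}\leq e^{\frac16}+\frac{1.725}s\leq1.182+0.22425L\leq0.2244L .
\end{equation}
Let $\mathcal{B}$ be the set of $t\in\z^n$ with $\sum_iW(st_i)<\sigma$. Since $e^{1.001}<2.722$,
\begin{equation}
|\mathcal{B}|\leq e^\sigma\Big(\sum_{k\in\z}e^{-W(sk)}\Big)^n\leq(0.611L)^n .
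\end{equation}
Every $t\in\mathcal{B}$ satisfies $s\sum_i|t_i|\leq2n$. So, for large $n$, a non-zero $t\in\mathcal{B}$ is non-zero modulo $Q$ and belongs to $\Gamma$ with probability $1/Q$. Thus \eqref{eq-gap} fails with probability at most $(611/612)^n$. When \eqref{eq-gap} holds, Theorem \ref{thm-criterion} shows that every set
\begin{equation}
E_{n,v}=\left\{\gamma\in\Sigma_{n,d_n}:a\cdot\gamma\equiv v\bmod Q\right\},\qquad v\in\z/Q\z,
\end{equation}
has property $(p,K)$ with $K=(1.001+\frac16)/0.001<1200$.

{\it Step 2: disjoint translates.} Define
\begin{equation}
B_n=\left\{z\in A_n:\xi^jz\notin A_n\text{ for }j=1,\dots,Q-1\right\}.
\end{equation}
For $1\leq j<Q$, the coordinates of $\xi^j$ are independent and uniformly distributed on the $Q$-th roots of unity. Since $|h|^2$ is Lipschitz on $\T$ with integral $1$, its average over any coset of these roots is at most $1+C/Q$, where $C$ depends only on $\rho$. By Markov's inequality, for every $z\in\T^n$,
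\begin{equation}
\Prob\big(\xi^jz\in A_n\big)\leq(0.615L)^{-n}(1+C/Q)^n .
\end{equation}
Summing over $j$ and integrating against $|F_n|^qdz$, we get
\begin{equation}
\Ex\int_{A_n\setminus B_n}|F_n|^qdz=O\big((612/615)^n\big).
\end{equation}
For each large $n$ we can therefore fix $a$ so that \eqref{eq-gap} holds and the last integral is at most twice its expectation. With these choices, Lemma \ref{lem-peak} gives
\begin{equation}\label{eq41}
\norm{F_n1_{B_n}}_q\rightarrow1,\qquad\norm{P_n-F_n1_{B_n}}_q\rightarrow0 .
\end{equation}

{\it Step 3: periodization.} For $v\in\z/Q\z$ and $\varphi\in L^q(\T^n)$, let
\begin{equation}
T_v\varphi(z)=Q^{-\frac1q}\sum_{j=0}^{Q-1}e^{-2\pi ijv/Q}\varphi(\xi^jz).
\end{equation}
The operator $T_v$ multiplies $z^\gamma$ by $Q^{1-1/q}$ if $a\cdot\gamma\equiv v$, and by $0$ otherwise. Hence $T_vP_n$ is an $E_{n,v}$-polynomial. Since $q\leq2$, Jensen's inequality and Parseval's identity on $\z/Q\z$ give
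\begin{equation}
\frac1Q\sum_v|T_v\varphi(z)|^q\leq\frac1Q\Big(\sum_j|\varphi(\xi^jz)|^2\Big)^{\frac q2}\leq\frac1Q\sum_j|\varphi(\xi^jz)|^q .
\end{equation}
Integrating this with $\varphi=P_n-F_n1_{B_n}$, we find $v$ such that
\begin{equation}\label{eq42}
\norm{T_vP_n-T_v(F_n1_{B_n})}_q\leq\norm{P_n-F_n1_{B_n}}_q .
\end{equation}
Put $E_n=E_{n,v}$, $f_n=T_vP_n$ and $g_n=T_v(F_n1_{B_n})$.

The sets $\xi^{-j}B_n$, $0\leq j<Q$, are pairwise disjoint, so $\norm{g_n}_q=\norm{F_n1_{B_n}}_q\rightarrow1$. The function $g_n$ vanishes outside a set of measure at most $Q(0.615L)^{-n}$, which tends to $0$. Hence $\norm{g_n}_{q/2}\rightarrow0$ by H\"older's inequality. Finally, $\norm{f_n-g_n}_q\rightarrow0$ by \eqref{eq41} and \eqref{eq42}, so $f_n$ has the same two properties.
\end{proof}

\subsection{Sets of integers}

We first show that property $(p,K)$ passes to sums over independent tori, up to a change of the constant. The proof uses translation invariance to produce independent copies of a polynomial with the same spectrum.

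\begin{lemma}\label{lem-sum}
Let $D_j\subseteq\z^{n_j}$ have property $(p,K)$, and let $\varphi_j$ be an $X$-valued $D_j$-polynomial, for $j$ in a finite set. Let $\zeta_j\in\T$ and $w_j\in\T^{n_j}$ be independent and uniformly distributed. Then $S=\sum_j\zeta_j\varphi_j(w_j)$ satisfies
\begin{equation}
\Ex\norm{S}^p\leq K'\big(\Ex\norm{S}^{\frac p2}\big)^2,
\end{equation}
where $K'$ depends only on $p$ and $K$.
\end{lemma}

\begin{proof}
Put $Y_j=\norm{\varphi_j(w_j)}^{\frac p2}$ and $t=2\,\Ex\max_jY_j$. We may assume that $t>0$. For $u\geq t$ we have $\Prob(\max_jY_j>u)\leq\frac12$, so \eqref{eq-max} gives
\begin{equation}
\sum_j\Prob(Y_j>u)\leq2\,\Prob\big(\max_jY_j>u\big).
\end{equation}
Integrating over $u\geq t$, we see that the numbers $\alpha_j=t^{-1}\Ex(Y_j-t)_+$ satisfy $\sum_j\alpha_j\leq1$.

Fix $j$ with $\alpha_j>0$, and let $N=\lceil1/\alpha_j\rceil\leq2/\alpha_j$. For $y=(y_1,\dots,y_N)\in(\T^{n_j})^N$, the map $z\mapsto(\varphi_j(y_iz))_{i\leq N}$ is a $D_j$-polynomial with values in $\ell^\infty_N(X)$. The function $Z(y,z)=\max_i\norm{\varphi_j(y_iz)}^{\frac p2}$ satisfies
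\begin{equation}
\int Z(y,z)\,dz\leq t+N\alpha_jt\leq3t .
\end{equation}
By property $(p,K)$, we have $\int Z(y,z)^2dz\leq9Kt^2$ for every $y$.

When $y$ and $z$ are uniformly distributed, $Z$ has the law of the maximum of $N$ independent copies of $Y_j$. For $u\geq2t$ we have $N\Prob(Y_j>u)\leq N\alpha_j\leq2$, so \eqref{eq-max} gives $\Prob(Y_j>u)\leq3\alpha_j\Prob(Z>u)$. Consequently,
\begin{equation}
\int_{2t}^\infty2u\,\Prob(Y_j>u)\,du\leq3\alpha_j\,\Ex Z^2\leq27K\alpha_jt^2 .
\end{equation}
The integral vanishes when $\alpha_j=0$. Summing over $j$, we obtain $\Ex\max_jY_j^2\leq(4+27K)t^2$. The vectors $\zeta_j\varphi_j(w_j)$ are independent and symmetric, so \eqref{eq-levy} and \eqref{eq-HJ} complete the proof.
\end{proof}

The next lemma is the classical lacunary substitution. We include the proof because we need exponents below $1$ and constants independent of $X$.

\begin{lemma}\label{lem-transfer}
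Let $(\delta_i)_{i\geq1}$ be positive integers and let $\mathcal{R}\subseteq(0,\infty)$ be finite. There are positive integers $(k_i)_{i\geq1}$ such that
\begin{equation}
\frac12\norm{\Phi}_r^r\leq\int_\T\norm{\Phi(z^{k_1},z^{k_2},\dots)}_X^rdz\leq2\norm{\Phi}_r^r
\end{equation}
for all $r\in\mathcal{R}$, all Banach spaces $X$, and all $X$-valued analytic polynomials $\Phi(z_1,z_2,\dots)$ of degree at most $\delta_i$ in each $z_i$.
\end{lemma}

\begin{proof}
Let $P$ be an $X$-valued polynomial on $\T$ of degree at most $D$ with $\sup_\T\norm{P}_X=1$. By Bernstein's inequality, $P$ is $D$-Lipschitz for the arc length. So the function $\norm{P(z)}_X^r$ has a modulus of continuity, and its integral has a positive lower bound, which depend only on $D$ and $r$. Given $\varepsilon>0$, it follows that for all sufficiently large $k$, depending only on $D$, $\mathcal{R}$ and $\varepsilon$,
\begin{equation}\label{eq43}
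e^{-\varepsilon}\norm{P}_r^r\leq\frac1k\sum_{z:\,z^k=w}\norm{P(z)}_X^r\leq e^\varepsilon\norm{P}_r^r,\qquad w\in\T,\ r\in\mathcal{R}.
\end{equation}
By homogeneity, this holds without the normalization of $P$.

Let $k_1=1$. Given $k_1,\dots,k_i$, choose $k=k_{i+1}$ so that \eqref{eq43} holds with $D=\sum_{l\leq i}\delta_lk_l$ and $\varepsilon=2^{-i}\log2$. Let
\begin{equation}
\Phi_i(z,z_{i+1},z_{i+2},\dots)=\Phi(z^{k_1},\dots,z^{k_i},z_{i+1},z_{i+2},\dots).
\end{equation}
This polynomial has degree at most $D$ in $z$, and $\Phi_{i+1}$ is obtained from it by substituting $z_{i+1}=z^k$. For every continuous function $\psi$ on $\T^2$ we have
\begin{equation}
\int_\T\psi(z,z^k)\,dz=\int_\T\frac1k\sum_{z:\,z^k=w}\psi(z,w)\,dw .
\end{equation}
Hence \eqref{eq43} gives $e^{-\varepsilon}\norm{\Phi_i}_r^r\leq\norm{\Phi_{i+1}}_r^r\leq e^\varepsilon\norm{\Phi_i}_r^r$. Since $\Phi$ involves finitely many variables, the lemma follows by multiplying these estimates.
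\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Take the sets $E_n$, $n\geq n_0$, from Proposition \ref{prop-finite}. Assign separate variables $(\zeta_n,w_n)\in\T\times\T^n$ to each $n$, and enumerate all their coordinates as $z_1,z_2,\dots$. Consider the monomials
\begin{equation}\label{eq-monomials}
\zeta_nw_n^\gamma,\qquad n\geq n_0,\ \gamma\in E_n .
\end{equation}
Each $z_i$ occurs in them with degree bounded by some $\delta_i$. Apply Lemma \ref{lem-transfer} with $\mathcal{R}=\{\frac p2,p,\frac q2,q\}$. The substitution $z_i=z^{k_i}$ turns each monomial \eqref{eq-monomials} into a positive power of $z$. Let $E$ be the set of the resulting exponents.

Every $X$-valued $E$-polynomial $f$ arises by this substitution from a finite sum $S=\sum_n\zeta_n\varphi_n(w_n)$, where $\varphi_n$ is an $E_n$-polynomial. By Lemmas \ref{lem-sum} and \ref{lem-transfer},
\begin{equation}
\norm{f}_p^p\leq2\,\Ex\norm{S}^p\leq2K'\big(\Ex\norm{S}^{\frac p2}\big)^2\leq8K'\norm{f}_{p/2}^p .
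\end{equation}
Thus $E$ has property $(p,8K')$. On the other hand, the substitution turns $\zeta_nf_n(w_n)$ into a scalar $E$-polynomial $\widetilde f_n$ with
\begin{equation}
\Vert\widetilde f_n\Vert_q^q\geq\tfrac12\norm{f_n}_q^q\rightarrow\tfrac12,\qquad\Vert\widetilde f_n\Vert_{q/2}^{q/2}\leq2\norm{f_n}_{q/2}^{q/2}\rightarrow0 .
\end{equation}
Hence $E$ is not a $\Lambda(q)$-set.
\end{proof}

\subsection{Invariant subspaces and central Fourier series}

From now on, $E$ is the set of Theorem \ref{thm-main} for $q=2$ and $p=1.04$. Let $L^1_E(\T)$ be the closed span of $\{z^k\}_{k\in E}$ in $L^1(\T)$.

\begin{corollary}
The translation invariant space $L^1_E(\T)$ is reflexive, but it is not isomorphic to a Hilbert space.
\end{corollary}

\begin{proof}
The $L^1$-norm and the $L^p$-norm are equivalent on $E$-polynomials, and $p>1$, so the space is reflexive. Suppose that it has an equivalent Hilbertian norm. Averaging the inner product over translations gives an equivalent Hilbertian norm for which the characters are orthogonal. This implies \eqref{eq-khintchine}, which is impossible because $E$ is not a $\Lambda(2)$-set.
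\end{proof}

On the non-Kac free orthogonal quantum groups $O_F^+$, all $L^r$-norms with $1\leq r<\infty$ are equivalent on central Fourier series \cite{Yo24}. In the Kac case, even an equivalence of two such norms on a set of characters need not extend to the $L^2$-norm. Let $(\chi_k)_{k\in\n_0}$ be the irreducible characters of $SU(2)$ or of $O_N^+$.

\begin{corollary}
Let $\mathbb{G}$ be $SU(2)$ or $O_N^+$ with $N\geq2$. For the finite central Fourier series $f=\sum_{k\in E}a_k\chi_{k-1}$ we have $\norm{f}_{L^p(\mathbb{G})}\lesssim\norm{f}_{L^1(\mathbb{G})}$, while $\norm{f}_{L^2(\mathbb{G})}\lesssim\norm{f}_{L^1(\mathbb{G})}$ fails.
\end{corollary}

\begin{proof}
The Haar state of $O_N^+$ is tracial, and its characters have the same joint distribution as those of $SU(2)$ by \cite{Ba96}. So we may take $\mathbb{G}=SU(2)$. Put $g(\theta)=\sum_{k\in E}a_k\sin k\theta$. Weyl's formulas give
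\begin{equation}\label{eq-weyl}
\norm{f}_{L^r(\mathbb{G})}^r=\frac1\pi\int_0^{2\pi}|g(\theta)|^r|\sin\theta|^{2-r}d\theta .
\end{equation}
Both $E$ and $-E$ are $\Lambda(p)$-sets, and the Riesz projection is bounded on $L^r(\T)$ for $1<r<p$. Hence $E\cup(-E)$ is a $\Lambda(p)$-set, and
\begin{equation}
\norm{f}_{L^p(\mathbb{G})}\lesssim\norm{g}_p\lesssim\norm{g}_{1/3}\lesssim\norm{f}_{L^1(\mathbb{G})}.
\end{equation}
The last step follows from \eqref{eq-weyl}, H\"older's inequality and the integrability of $|\sin\theta|^{-\frac12}$.

Finally, $\norm{f}_{L^2(\mathbb{G})}=(\sum_k|a_k|^2)^{\frac12}$, while \eqref{eq-weyl} gives
\begin{equation}
\norm{f}_{L^1(\mathbb{G})}\leq2\norm{g}_1\leq2\Big\Vert\sum_{k\in E}a_kz^k\Big\Vert_1 .
\end{equation}
So $\norm{f}_{L^2(\mathbb{G})}\lesssim\norm{f}_{L^1(\mathbb{G})}$ would make $E$ a $\Lambda(2)$-set.
\end{proof}

\end{document}
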